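\documentclass[12pt]{amsart}
\usepackage{amsfonts, amsmath, amsthm}

\newtheorem{pro}{Proposition}[section]
\newtheorem{thm}[pro]{Theorem}
\newtheorem{lem}[pro]{Lemma}
\newtheorem{prob}[pro]{Problem}
\newtheorem{cor}[pro]{Corollary}
\newtheorem{quest}[pro]{Question}
\newtheorem*{proA}{Proposition \ref{p:main}}
\newtheorem*{proB}{Proposition \ref{p:diagram}}
\newtheorem*{corA}{Corollary \ref{c:iso}}
\theoremstyle{definition}
\newtheorem{dfn}[pro]{Definition}

\newcommand{\NP}{{\sc NP}}
\newcommand{\PS}{{\sc PSPACE}}
\newcommand{\brep}{{\sc rep}}
\newcommand{\bor}{{\sc or}}
\newcommand{\tw}{\operatorname{tw}}

\title{Deciding Tightness is PSPACE-Hard}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that it is \PS-hard to decide whether a contact surgery diagram describes a tight contact structure on a closed 3-manifold. It is also \PS-hard to decide whether two Stein fillable contact 3-manifolds are contactomorphic. Both results come from polynomial time reductions of reconfiguration problems for Boolean formulas.
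\end{abstract}

\maketitle

\section{Introduction}

The complexity of problems about 3-manifolds has been studied extensively. Knot genus is \NP-complete \cite{AHT}, Heegaard genus is \NP-hard \cite{BDS}, and upper and lower bounds continue to appear \cite{Lac26, TT}. Much less is known once the manifold carries a contact structure. This paper gives a lower bound for the first question one asks about such a structure: is it tight?

A contact 3-manifold is {\em overtwisted} if it contains an embedded disk that is tangent to the contact planes along its boundary, and {\em tight} otherwise. Overtwisted structures are classified by homotopy theory \cite{El89}, whereas tight ones reflect the topology of the manifold \cite{El92, CGH}. Every closed contact 3-manifold has a {\em contact surgery diagram}, the front of a Legendrian link in $S^3$ with a coefficient $\pm1$ on each component \cite{DG04}. This gives a decision problem.

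\begin{prob}{\sc Tightness:}
Given a contact surgery diagram, is the closed contact manifold that it describes tight?
\end{prob}

Honda reduced tightness on a handlebody to a finite search \cite{Ho02}. For closed manifolds there are characterizations in terms of open books, due to Honda, Kazez and Mati\'c \cite{HKM} and to Wand \cite{Wa}, which quantify over infinitely many open books. To our knowledge no hardness result, not even \NP-hardness, was previously known. We prove:

\begin{thm}
\label{t:main}
{\sc Tightness} is \PS-hard.
\end{thm}

Hence, unless \NP\ $=$ \PS, neither tightness nor overtwistedness has certificates that can be checked in polynomial time. By contrast, incompressibility of the boundary of a 3-manifold, a topological counterpart of tightness, lies in both \NP\ and co-\NP\ (see \cite{Lac26}).

Our starting point is the method of Bachman, Derby-Talbot and Sedgwick \cite{BDS}. They translate a Boolean formula into link exteriors glued along tori, and choose the gluings so that a global question splits into questions about these blocks. Truth values are then read from the tori. We use the same design with contact blocks. The new feature is that a torus can be isotoped, which may change its truth value. So the manifold records how one can travel between satisfying assignments.

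Let $Q$ be a formula in conjunctive normal form. A {\em flip} changes one variable of a satisfying assignment so as to give another satisfying assignment.

\begin{prob}{\sc Reconfiguration:}
Given $Q$, a satisfying assignment $\sigma$, and a variable $z$ that is true in $\sigma$, can $z$ be made false by a sequence of flips?
\end{prob}

This problem is \PS-complete by work of Hearn and Demaine \cite{HD}. Since \PS\ is closed under complement, Theorem \ref{t:main} follows from two propositions.

\begin{proA}
For each instance $(Q,\sigma,z)$ of {\sc Reconfiguration}, the closed contact manifold $N_Q$ of Section \ref{s:construct} is overtwisted if and only if $z$ can be made false.
\end{proA}

We build $N_Q$ from two kinds of block. The \brep\ block copies a literal and the \bor\ block checks a clause. Flips are realized by passing Legendrian stabilizations from block to block. The main work is to show that no other isotopy of the tori achieves more, although a torus may acquire extra dividing curves or stop between two truth values. In \cite{BDS} the blocks are isolated from each other by high distance gluings. Here we arrange that each block sees its neighbor as a solid torus, up to connected sum. This property survives every isotopy, and it lets us study each block inside a closed tight manifold of its own.

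\begin{proB}
Contact surgery diagrams for the manifolds of Section \ref{s:construct} can be produced in polynomial time.
\end{proB}

The same blocks apply to the classification problem. The homeomorphism problem for 3-manifolds is known to be at least as hard as graph isomorphism \cite{Lac17}. For its contact analogue we obtain a much stronger bound.

\begin{corA}
It is \PS-hard to decide whether two contact surgery diagrams describe contactomorphic manifolds, even if both are promised to be Stein fillable structures on the same graph manifold.
\end{corA}

Section \ref{s:convex} collects facts about convex tori and describes our gluings. Section \ref{s:construct} assembles the blocks and proves Proposition \ref{p:main} and Corollary \ref{c:iso}. Section \ref{s:drawing} constructs the blocks and proves Proposition \ref{p:diagram}. Section \ref{s:questions} poses some questions. The two results that control isotopies of tori are proved in an appendix, Section \ref{s:appendix}.

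\section{Convex tori and gluings}
\label{s:convex}

Contact structures are positive and co-oriented. We use convex surface theory as developed in \cite{Gi91, Ho00}. In particular, a gluing of convex boundaries is determined by a map that matches the dividing sets, up to isotopy through such maps.

Let $K$ be a knot with meridian $\mu$ and framing $\lambda$. On a torus parallel to the boundary of its tubular neighborhood, the curve $q\lambda+p\mu$ has {\em slope} $p/q$. The dividing set of a convex torus in a tight manifold consists of an even number of parallel essential curves, and their slope is the {\em slope of the torus}.

If $K$ is Legendrian, $\tw(K)$ is the slope of its contact framing and $N(K)$ is a standard neighborhood. If $K$ is also oriented, it has stabilizations $S_\pm K\subset N(K)$, with $\tw(S_\pm K)=\tw(K)-1$. We will need the following facts.

\begin{enumerate}
\item[(F1)] Let $V$ be a tight solid torus with convex boundary of slope $t$. Then $t\neq\infty$, and every convex torus in $V$ parallel to $\partial V$ has slope in $(-\infty,t]$. Each rational number in this interval is the slope of such a torus with two dividing curves \cite{Gi00, Ho00}.

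\item[(F2)] A tight solid torus whose boundary has two dividing curves of integer slope $t$ is determined, rel boundary, by the characteristic foliation there. It is a standard neighborhood of a Legendrian core with $\tw=t$ \cite{Ho00}.

\item[(F3)] Between two slopes that are adjacent in the Farey graph there are exactly two {\em basic slices}, that is, minimally twisting tight structures on $T^2\times I$ with two dividing curves at each end. They are distinguished by a sign, that of the relative Euler class. The manifolds $N(K)-N(S_\pm K)$ realize both signs \cite{Ho00, EH01a}.

\item[(F4)] Stack basic slices whose slopes run through $[-\infty,0]$ and $[0,1]$. If their signs disagree, then the union is overtwisted \cite[Theorem 4.25]{Ho00}.

\item[(F5)] Suppose a Legendrian link in a tight manifold bounds a connected oriented surface $\Sigma$. Then its twisting numbers, measured against $\Sigma$, sum to at most $-\chi(\Sigma)$ \cite{El92}.

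\item[(F6)] A contact connected sum is tight if and only if both summands are. A tight structure on a connected sum is a contact connected sum \cite{Co, El92}.
\end{enumerate}

\begin{dfn}
\label{d:glue}
Let $K$ and $K'$ be disjoint oriented Legendrian knots in a possibly disconnected contact manifold. To {\em glue $K$ to $K'$}, delete $N(K)$ and $N(K')$ and identify the two boundary tori, matching meridian with meridian and dividing set with dividing set.
\end{dfn}

Two such identifications give a positive co-oriented contact manifold. They differ by the contact involution of $N(K')$ that reverses $K'$. The next lemma fixes our choice between them. It is the analogue of the rule that stabilizations pass across a connected sum \cite{EH03}.

\begin{lem}
\label{l:transfer}
For one of the two conventions, gluing $S_+K$ to $K'$ and gluing $K$ to $S_+K'$ give contactomorphic manifolds. The contactomorphism is the identity outside $N(K)\cup N(K')$.
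\end{lem}

\begin{proof}
Gluing $S_+K$ to $K'$ amounts to joining $\partial N(K)$ to $\partial N(K')$ by a basic slice. So does gluing $K$ to $S_\pm K'$. In all three cases the induced map on homology is the same. Up to a common sign, it sends $\mu$ to $-\mu'$ and $\ell$ to $\ell'-\mu'$, where $\ell$ and $\ell'$ are the contact framings of $K$ and $K'$. By (F3) the first slice agrees with one of the other two. Which one depends only on the convention, and changing the convention exchanges $S_+K'$ with $S_-K'$.
\end{proof}

This gluing is Avdek's Liouville connect sum along an annulus \cite{Av}; see also \cite{Ad}. It is realized by attaching a Weinstein 1-handle with feet on $K$ and $K'$, and then a Weinstein 2-handle along the connected sum of $K$ and $K'$ over the 1-handle. In particular, it preserves Stein fillability.

Now let $L$ be a framed, oriented Legendrian link in a closed contact manifold $Y$. Glue all components of $L$ in pairs, and call the result $M$. Let $\mathcal T\subset M$ be the union of the gluing tori.

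\begin{dfn}
A {\em position} is a convex surface in $M$ together with a smooth isotopy to it from $\mathcal T$. Two positions are {\em adjacent} if one is obtained from the other by pushing a single torus across a copy of $T^2\times I$ that misses the remaining tori.
\end{dfn}

Every position is joined to $\mathcal T$ by a finite sequence of adjacent positions. This is the {\em isotopy discretization} of Colin \cite{Co} and Honda \cite{Ho02}. To see it, divide the isotopy into short intervals during which the tori stay in disjoint product neighborhoods. For each interval, move each torus out to a convex torus near the edge of its neighborhood, and then back in to its new location.

The isotopy carries meridians and framings along. So in any position, each component $K$ of $L$ has a slope $t(K)$, the slope of the corresponding torus in the coordinates of $K$. (The tori have slopes because $M$ will always be tight.) Initially $t(K)=\tw(K)$. If $K$ is glued to $K'$, the change of coordinates gives
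\begin{equation}
\label{e:edge}
t(K)+t(K')=\tw(K)+\tw(K').
\end{equation}

A {\em dual sphere} for $K$ is an embedded sphere in $Y$ meeting $K$ transversely in one point. It may meet the other components of $L$. Proposition \ref{p:fill} of the appendix says the following. If $Y$ is tight and every component of $L$ has a dual sphere, then $M$ is tight. Moreover, the slopes $t(K)$ of any position are the boundary slopes of disjoint neighborhoods of the components of $L$, for some tight contact structure on $Y$.

\section{Constructing $N_Q$}
\label{s:construct}

The aim of this section is to define $N_Q$ and establish:

\begin{pro}
\label{p:main}
For each instance $(Q,\sigma,z)$ of {\sc Reconfiguration}, the closed contact manifold $N_Q$ is overtwisted if and only if $z$ can be made false.
\end{pro}

\subsection{Preparing the formula}

Hearn and Demaine \cite{HD} consider orientations of a trivalent graph, subject at each vertex to one clause of length three or to two clauses of length two. A move reverses one edge. They show that it is \PS-complete to decide whether a given edge can be reversed, and also whether two given orientations are connected. So {\sc Reconfiguration} is \PS-complete for clauses of length at most three, and we consider only such instances. The question of whether two satisfying assignments are joined by flips is \PS-complete as well (see also \cite{GKMP}).

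\begin{lem}
\label{l:prepare}
In both problems we may assume the following, after a polynomial time change of the instance.
\begin{enumerate}
\item Each clause has three literals, possibly repeated, and the first is negative. No clause contains a variable and its negation.
\item There are two variables $f$ and $g$ that are true in the given assignments and can never be flipped.
\item Each literal occurs at least three times. A literal of a variable other than $f$ and $g$ has a number of occurrences shared by no other literal.
\end{enumerate}
\end{lem}

\begin{proof}
Delete tautological clauses, and lengthen short ones by repetition. Add new variables $f$ and $g$, set to true, with the clauses $(\lnot f\lor g\lor g)$ and $(\lnot g\lor f\lor f)$. These force $f=g$, which gives (2).

Replace each clause $(x\lor y\lor u)$ that has no negative literal by
\[(\lnot w\lor x\lor y)\land(\lnot f\lor w\lor u),\]
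where $w$ is new. When $f$ is true, some value of $w$ is permitted exactly when the old clause holds. Extend the given assignments by permitted values. Making an old variable true can only enlarge the set of permitted values. So if two old assignments differ by a flip, some value of $w$ is permitted for both. Sequences of flips therefore lift to the new formula, and they clearly project to the old one. This gives (1).

For (3), add copies of $(\lnot f\lor g\lor \ell)$ for the literals $\ell$ of the other variables until their numbers of occurrences are distinct and at least three. Then repeat the two clauses that force $f=g$ until the four literals of $f$ and $g$ are the most frequent.
\end{proof}

\subsection{Assembling the blocks}

A block is a framed, oriented link of three components in a Stein fillable manifold. Each component has a dual sphere. A block has a list of {\em states} in $\{0,1\}^3$, and for each state a Legendrian representative with those twisting numbers. Lowering one entry of a state from $1$ to $0$ applies $S_+$ to that component, up to Legendrian isotopy of the link. Section \ref{s:blocks} constructs two blocks.

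\begin{itemize}
\item \brep\ has an {\em input} $A$ and {\em outputs} $B_1,B_2$. Its states are the vectors $(a,b_1,b_2)$ with $a+b_i\le1$ for $i=1,2$. In any tight structure on the ambient manifold, the boundary slopes of disjoint neighborhoods of the components satisfy
\begin{equation}
\label{e:rep}
t(A)+t(B_i)\le 1.
\end{equation}

\item \bor\ has three inputs $C,D_1,D_2$. Every vector except $(1,1,1)$ is a state. In any tight structure on the ambient manifold, the boundary slopes of disjoint neighborhoods satisfy
\begin{equation}
\label{e:or}
t(C)<1\quad\text{or}\quad t(D_1)\le0\quad\text{or}\quad t(D_2)\le 0.
\end{equation}
\end{itemize}

For each literal $\ell$, glue \brep\ blocks, output to input, into a binary tree with one free output for each occurrence of $\ell$. Call its free input $A_\ell$. For each clause take an \bor\ block, and glue its inputs to free outputs of the trees of its three literals, using $C$ for the first. Finally, for each variable $x$, glue $A_x$ to $A_{\lnot x}$.

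A {\em labelling} is a choice of state for each block so that the labels of each glued pair sum to $1$. It determines a closed contact manifold, by Definition \ref{d:glue}.

A satisfying assignment $\sigma$ determines a labelling as follows. If $\ell$ is true, give label $1$ to every output in its tree. Give label $0$ to every input in its tree and to the \bor\ inputs glued to the tree. If $\ell$ is false, use the opposite labels. Each \bor\ block receives a $0$ because its clause is satisfied. Call the resulting manifold $M(Q,\sigma)$. It is Stein fillable.

To detect the value of $z$, give the tree of $\lnot z$ one more free output and attach a further \brep\ block to it, the {\em trigger}. Its input is labelled like the other inputs of that tree. Its two outputs are exceptional: they always have label $0$, and they are glued to each other along a torus $T_0$. For this one gluing, the choice between the two identifications will be made in the proof of Proposition \ref{p:main}; it does not depend on $Q$. Call the result $M^z(Q,\sigma)$.

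Now cut $M^z(Q,\sigma)$ along $T_0$ and reglue by a single Dehn twist parallel to the dividing curves. The direction of the twist is also fixed in that proof. The result is $N_Q$.

\subsection{Proof of Proposition \ref{p:main}}

The first two lemmas hold both with and without the trigger.

\begin{lem}
\label{l:flip}
If $\sigma$ and $\sigma'$ differ by a flip, then their manifolds are contactomorphic. If the trigger is present, the contactomorphism preserves $T_0$.
\end{lem}

\begin{proof}
Suppose two labellings differ by exchanging the labels of one glued pair. By Lemma \ref{l:transfer} they give contactomorphic manifolds, and the other gluing tori are preserved. So it is enough to join the two labellings by such exchanges.

Let $\ell$ be the literal that is true in $\sigma$ and false in $\sigma'$. A clause containing $\ell$ does not contain $\lnot\ell$, so it has a literal that is true in both assignments. We may therefore exchange labels wherever the tree of $\ell$ meets an \bor\ block.

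Now work toward the root of that tree. Once both outputs of a \brep\ block have label $0$, its input may be raised to $1$, which lowers the label of its partner. The last such exchange raises $A_\ell$ and lowers $A_{\lnot\ell}$. Finally, carry out the reverse process in the tree of $\lnot\ell$.
\end{proof}

Given a position, declare a variable $x$ to be {\em true} if $t(A_x)\le0$, and {\em false} otherwise.

\begin{lem}
\label{l:read}
The assignment defined by any position satisfies $Q$ and is joined to $\sigma$ by flips.
\end{lem}

\begin{proof}
By Proposition \ref{p:fill}, conditions \eqref{e:rep} and \eqref{e:or} hold in every position. Let $A$ and $B$ be the input and an output of a \brep\ block, with $B$ glued to an input $A'$. By \eqref{e:edge} and \eqref{e:rep},
\[t(A')=1-t(B)\ge t(A).\]
Thus every input in the tree of $\ell$, or glued to it, has slope at least $t(A_\ell)$.

We also have $t(A_x)+t(A_{\lnot x})=1$. Hence a false positive literal $\ell$ has $t(A_\ell)>0$, and a false negative literal has $t(A_\ell)\ge1$. The first literal of each clause is negative. So the \bor\ block of a false clause would have $t(C)\ge1$, $t(D_1)>0$ and $t(D_2)>0$, contrary to \eqref{e:or}. Every position therefore defines a satisfying assignment.

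The initial position defines $\sigma$. Adjacent positions differ in one torus, so their assignments are equal or differ by a flip. Isotopy discretization completes the proof.
\end{proof}

\begin{proof}[Proof of Proposition \ref{p:main}]
Write $A,B_1,B_2$ for the components of the trigger.

Suppose that $z$ cannot be made false. By Lemma \ref{l:read} and its proof, every position in $M^z(Q,\sigma)$ has $t(A)\ge t(A_{\lnot z})\ge1$. Then \eqref{e:rep} gives $t(B_1)\le0$ and $t(B_2)\le0$, while \eqref{e:edge} gives $t(B_1)+t(B_2)=0$. So $t(B_1)=0$.

Any isotopy of $T_0$ to a convex torus extends to a position: extend it to an ambient isotopy, and perturb the other tori. Hence no isotopy changes the slope of $T_0$. Since $M^z(Q,\sigma)$ is tight, Proposition \ref{p:twist} of the appendix shows that $N_Q$ is tight.

Now suppose that $z$ can be made false. By Lemma \ref{l:flip} we may build $N_Q$ from an assignment in which $z$ is false. The trigger is then in state $(0,0,0)$, which is obtained from $(0,1,1)$ by stabilizing both outputs. So there is a basic slice on each side of $T_0$. In the coordinates of $B_1$, their slopes run through $[-1,0]$ and $[0,1]$.

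A Dehn twist along slope $0$ sends each slope $1/m$ to $1/(m\pm1)$. Choose its direction so that, after regluing, the first slice runs through $[-\infty,0]$. The two identifications available at $T_0$ differ by reversing $B_2$, so they give opposite signs to this slice. Choose the one for which the signs of the two slices disagree. Neither choice depends on $Q$. By (F4), $N_Q$ is overtwisted.
\end{proof}

Without the trigger, the construction compares two assignments.

\begin{cor}
\label{c:iso}
It is \PS-hard to decide whether two contact surgery diagrams describe contactomorphic manifolds, even if both are promised to be Stein fillable structures on the same graph manifold.
\end{cor}

\begin{proof}
The manifolds $M(Q,\sigma)$ and $M(Q,\sigma')$ are Stein fillable. They are diffeomorphic, since the smooth gluing maps do not depend on the labelling. By Proposition \ref{p:diagram}, it suffices to show that they are contactomorphic exactly when $\sigma$ and $\sigma'$ are joined by flips. Lemma \ref{l:flip} gives one direction.

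For the other, we use the fibrations in Lemmas \ref{l:rep} and \ref{l:or}. Each block exterior is a pair of pants times a circle. The fiber has slope $0$ on a \brep\ input, $1$ on a \brep\ output, and $\infty$ on an \bor\ input. Each gluing acts on slopes by $t\mapsto1-t$. So fibers match along the tori inside a tree, and along no others. The JSJ decomposition therefore has a piece with three boundary tori for each clause, and a piece with $n+1\ge4$ boundary tori for each literal that occurs $n$ times.

Let $h\colon M(Q,\sigma')\to M(Q,\sigma)$ be a contactomorphism. The images of the JSJ tori are convex and isotopic to the JSJ tori of $M(Q,\sigma)$, so they extend to a position.

Let $x$ be a variable other than $f$ and $g$. By Lemma \ref{l:prepare}(3), $h$ preserves the pieces of $x$ and $\lnot x$ up to isotopy. It therefore preserves the torus between them, the orientation of that torus, and its two fiber slopes. So $h$ acts on the homology of this torus by $\pm I$ and preserves all slopes. Thus the position gives $x$ the value $\sigma'(x)$.

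By Lemma \ref{l:read}, the assignment of this position is joined to $\sigma$ by flips. In particular it makes $f$ and $g$ true, so it equals $\sigma'$.
\end{proof}

\section{Drawing $N_Q$}
\label{s:drawing}

We now supply the blocks, and then prove:

\begin{pro}
\label{p:diagram}
Contact surgery diagrams for $M(Q,\sigma)$ and $N_Q$ can be produced in polynomial time.
\end{pro}

\subsection{Blocks from Legendrian links}
\label{s:blocks}

Give $S^2\times S^1$ its Stein fillable contact structure. The first block is a version of the twisted copies of a Legendrian knot studied by Dalton, Etnyre and Traynor \cite{DET}.

\begin{lem}[\brep]
\label{l:rep}
There is a \brep\ block in $S^2\times S^1$. Its exterior is a pair of pants times a circle, with fiber slope $0$ on $A$ and $1$ on each $B_i$.
\end{lem}

\begin{proof}
The link is $\{\text{three points}\}\times S^1$, so each component has a dual sphere. Frame it so that the product framing has slope $0$ on $A$ and slope $1$ on each $B_i$.

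Let $K$ be an oriented Legendrian representative of $\{\text{point}\}\times S^1$. Changing the product structure by rotations of $S^2$, we may assume that $K$ has twisting $1$ against the product framing. Then $\partial N(S_+K)$ has two Legendrian divides $E_1,E_2$ in the direction of the product framing. They have twisting $0$ against that framing. Let $R_1,R_2$ be Legendrian ruling curves of $\partial N(K)$ in the same direction. Each meets the dividing set twice, so it has twisting $-1$ against the product framing.

Join $R_i$ to $E_i$ by disjoint convex annuli in $N(K)-N(S_+K)$. The dividing set of the $i$th annulus has two endpoints on $R_i$ and none on $E_i$, so it has a boundary-parallel arc. Thus $R_i$ is a stabilization of a Legendrian knot $R_i'$ within a thin neighborhood of this annulus \cite{EH01a}. Orient $R_i$ so that the stabilization is positive. The two neighborhoods miss each other and $S_+K$.

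In state $(1,0,0)$ use the link $K\cup R_1\cup R_2$. In state $(0,b_1,b_2)$ use $S_+K$, together with $R_i$ if $b_i=0$ and $R_i'$ if $b_i=1$. These links have the required twisting numbers and are related by the required stabilizations.

It remains to prove \eqref{e:rep}. The complement of the neighborhood of $A$ is a tight solid torus with core $B_i$. In the coordinates of $B_i$ its boundary has slope $1-t(A)$. By (F1), $t(B_i)\le1-t(A)$.
\end{proof}

For integer slopes, condition \eqref{e:or} will follow from (F5). We need it for all rational slopes, because it is what stops a partly moved torus from counting as both true and false. The proof uses the vertical annulus technique of Etnyre and Honda \cite{EH01b}.

\begin{lem}[\bor]
\label{l:or}
There is an \bor\ block in $(S^2\times S^1)\#(S^2\times S^1)$. Its exterior is a pair of pants times a circle, with meridional fibers.
\end{lem}

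\begin{proof}
Let $W(a,b)$ be the sublink $A\cup B_1$ of the \brep\ block in state $(a,b,0)$. Form the connected sum $W(a_1,d_1)\#W(a_2,d_2)$ of both the manifolds and the links, along the two copies of $A$. Call the summed component $C$ and the others $D_1,D_2$. Each has a dual sphere.

The exterior consists of two copies of $T^2\times I$ joined along a meridional annulus, so it has the stated form. Keep the framings of the $D_i$. Against the sum of the framings of the copies of $A$, the knot $C$ has twisting $a_1+a_2+1$ \cite{EH03}. Shift its framing by one, so that $\tw(C)=a_1+a_2$. Assign links to states by
\begin{align*}
(0,d_1,d_2)&\mapsto W(0,d_1)\#W(0,d_2),\\
(1,0,d_2)&\mapsto W(1,0)\#W(0,d_2),\\
(1,d_1,0)&\mapsto W(0,d_1)\#W(1,0).
\end{align*}
A stabilization of either summand is a stabilization of the sum. So the two links assigned to $(1,0,0)$ agree, both being $W(1,0)\#W(1,0)$ with $C$ positively stabilized. For the same reason, lowering any entry of a state is a positive stabilization.

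We turn to \eqref{e:or}. In each summand, $A$ and $B_1$ cobound a product annulus. The boundary sum of these annuli is a section of the fibered exterior, with slopes $-1,1,1$ on $C,D_1,D_2$. Twisting along vertical annuli changes these integers but preserves their sum. So there is also a section $P$ with slopes $1,0,0$.

Suppose that, in some tight structure, there are disjoint neighborhoods $V,V_1,V_2$ of $C,D_1,D_2$ with $t(C)\ge1$ and $t(D_1),t(D_2)>0$. By (F1) we may shrink $V_1$ and $V_2$ until both have two dividing curves of slope $1/k$, for some integer $k\ge1$. Among all such pairs of solid tori, isotopic to the given pair in the complement of $V$, choose one with $k$ least.

If $k=1$, then by (F1) and (F2) the three solid tori have Legendrian cores with $\tw=1$. Their twisting numbers against $P$ are $0,1,1$. Since $-\chi(P)=1$, this contradicts (F5).

So $k\ge2$. Make the rulings of $\partial V_1$ and $\partial V_2$ meridional, and join two ruling curves by a convex vertical annulus $\Sigma$ that misses $V$. Its dividing set has $2k$ endpoints on each boundary component.

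Suppose some dividing arc is boundary-parallel, say at $V_1$. It yields a bypass along a meridian. By \cite[Lemma 3.15]{Ho00}, attaching this bypass thickens $V_1$ to slope $1/(k-1)$, the largest Farey neighbor of $1/k$. A new vertical annulus then has $2k-2$ endpoints at $V_1$ and $2k$ at $V_2$. It has a boundary-parallel arc at $V_2$, so $V_2$ also thickens to slope $1/(k-1)$. This contradicts the choice of $k$.

Hence every dividing arc crosses $\Sigma$. Round the edges of a neighborhood of $V_1\cup\Sigma\cup V_2$ \cite[Lemma 3.11]{Ho00}. Its boundary is a convex torus. Measured against $P$, its slope is the sum of $1/k$ from each $V_i$ and $\pm1/k$ from the four rounded edges. Seen from $C$ the sign is reversed, so in the coordinates of $C$ the slope is
\[1-\frac{2\pm1}{k}<1.\]
But this torus bounds a tight solid torus that contains $V$, with $\partial V$ parallel to it. This contradicts (F1).
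\end{proof}

\subsection{Proof of Proposition \ref{p:diagram}}

\begin{proof}
There are finitely many blocks and states. Fix once and for all a front for each, in Gompf's standard form for links in connected sums of copies of $S^2\times S^1$ \cite{Go}. The number of blocks used is linear in the length of the prepared formula.

We perform the gluings with handles, as in Section \ref{s:convex}. Choose a spanning tree in the graph of gluings, and add the blocks one at a time along it. For these gluings the 1-handle joins two different manifolds, so it forms their connected sum. Using Legendrian Reidemeister moves, pull a cusp of $K$ to the right of the existing diagram and a cusp of $K'$ to the left of the new block. Join the two cusps. For each remaining pair, pull out cusps in the same way and join them over a new 1-handle.

Each of these steps lengthens two pairs of strands, which need cross any other strand only a bounded number of times. So the front has polynomial size and is found in polynomial time. Give each summed knot the coefficient $-1$, and replace each 1-handle by a Legendrian unknot with coefficient $+1$ \cite{DG09}. This presents $M(Q,\sigma)$, and in the same way $M^z(Q,\sigma)$.

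Regluing $T_0$ by a Dehn twist is contact $(\pm1)$-surgery on a Legendrian curve in $T_0$ parallel to the dividing set (see \cite{Ho02}). This curve is a Legendrian push-off of an output of the trigger. We include it in the fixed front of the trigger, and obtain a diagram of $N_Q$.
\end{proof}

\section{Open Questions}
\label{s:questions}

Our results are lower bounds, and we have not addressed upper bounds.

\begin{quest}
Is {\sc Tightness} in \PS?
\end{quest}

The construction needs many essential tori, and the cycles in its graph of gluings make the first Betti number large.

\begin{quest}
Is {\sc Tightness} \PS-hard for hyperbolic manifolds, or for rational homology spheres?
\end{quest}

Finally, the isotopies of Lemma \ref{l:flip} consist of moving stabilizations between the components of a link.

\begin{quest}
Is it \PS-hard to decide whether two Legendrian links in the standard $S^3$ are Legendrian isotopic?
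\end{quest}

\section{Appendix: Isotopies of the gluing tori}
\label{s:appendix}

Both results below follow the state traversal method of Colin and Honda \cite{Co, Ho02}: find a property of the cut open manifold that implies tightness and survives each step of an isotopy. Filling the pieces with solid tori also appears, in the study of symplectic fillings, in work of Christian and Menke \cite{CM}.

\begin{pro}
\label{p:fill}
Let $M$ be obtained by gluing in pairs the components of a Legendrian link $L$ in a closed tight manifold $Y$. Suppose every component has a dual sphere. Then for any position, $M$ cut along that position can be filled by contact solid tori along the meridians so as to give a tight contact structure on $Y$. The solid torus at $K$ has boundary slope $t(K)$. Moreover, $M$ is tight.
\end{pro}

\begin{proof}
Let $X$ and $X'$ be connected contact manifolds with the same, possibly empty, boundary. Write $X\sim X'$ if they become contactomorphic rel boundary after taking connected sums with closed tight manifolds. This is an equivalence relation. It is preserved when the same manifold is glued to both, and by (F6) it preserves tightness.

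Fix a position, and let $X$ be $M$ cut along it. Its boundary has one torus $T_K$ for each component $K$ of $L$. A {\em filling} attaches to each $T_K$ a contact solid torus $V_K$ whose meridian is that of $K$. Let $Z_K$ be the complement of $V_K$ in its component of the filled manifold. If $K$ is glued to $K'$, then $Z_K$ and $V_{K'}$ have the same boundary torus and lie on the same side of it. Call the filling {\em balanced} if
\begin{enumerate}
\item the filled manifold is tight, and
\item $Z_K\sim V_{K'}$ and $Z_{K'}\sim V_K$ for every glued pair $K,K'$.
\end{enumerate}
We will show that every position has a balanced filling.

The dual sphere of $K$ gives a disk in $Z_K$ bounded by the meridian. So $Z_K$ is smoothly the connected sum of a closed manifold and a solid torus with that meridian. By (F6), every tight structure on $Z_K$ is equivalent under $\sim$ to a tight structure on this solid torus.

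For the initial position take $V_K=N(K)$. Condition (1) holds because $Y$ is tight. Each $Z_K$ is equivalent to a tight solid torus with two dividing curves of integer slope. Its meridian is that of $V_{K'}$, so it equals $V_{K'}$ by (F2). This gives (2).

Now suppose a position has a balanced filling, and consider an adjacent position. It is obtained by removing a collar $R\cong T^2\times I$ of some $T_K$ from $X$, and attaching $R$ at $T_{K'}$. The manifold $Z_K-R$ is tight, so it is equivalent to a tight solid torus $U$ with the correct meridian. Therefore
\[R\cup U\sim Z_K\sim V_{K'}.\]

We change the filling in two steps. First, keep the old position and replace $V_{K'}$ by a copy of $R\cup U$. This alters $V_{K'}$, the components of the filled manifold, each $Z_J$, and $Z_K-R$ only within their equivalence classes. So the filling is still balanced, and still $Z_K-R\sim U$.

Second, keep the filled manifold fixed and move two tori inside it. Enlarge $V_K$ to $V_K\cup R$, and shrink $R\cup U$ to $U$. What remains outside the solid tori is $M$ cut along the new position. Condition (1) is unaffected, as is condition (2) for all other pairs. For the pair $K,K'$, condition (2) now reads
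\[Z_K-R\sim U\qquad\text{and}\qquad Z_{K'}\cup R\sim V_K\cup R,\]
and both hold. Nothing here requires $K$ and $K'$ to lie in different components of $Y$.

By isotopy discretization, every position has a balanced filling. Finally, $\mathcal T$ can be smoothly isotoped off any embedded disk in $M$ and then made convex. Its complement is then tight, so the disk is not overtwisted.
\end{proof}

Let $S$ be a convex torus with essential dividing curves in a contact manifold $M$. Write $M(S,k)$ for the result of cutting along $S$ and regluing by the $k$th power of a Dehn twist along a curve $c$, parallel to and disjoint from the dividing set. This does not depend on $c$, since any two such twists are isotopic through maps that preserve the dividing set.

\begin{pro}
\label{p:twist}
Let $T$ be a convex torus in a closed tight manifold $M$. Suppose that no isotopy of $T$ to a convex torus changes its slope. Then $N=M(T,k)$ is tight for every $k$.
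\end{pro}

\begin{proof}
Call a convex torus $S\subset N$ {\em good} if its dividing curves are essential and some contactomorphism $N(S,-k)\to M$ takes $S$ to a torus isotopic to $T$. The torus $T$ is good, and goodness is preserved by isotopy through convex tori. The complement of a good torus embeds in $M$, so it is tight.

Let $S$ be good, and let $S'$ be obtained from it by attaching a bypass along an arc $\gamma$. The bypass lies in the complement of $S$, so it is also a bypass for $S$ in $M$. The arc $\gamma$ consists of two subarcs, each in one annulus between dividing curves.

Suppose that $S$ has two dividing curves and that each subarc joins the two sides of its annulus. Then the bypass changes the slope of $S$ in $M$ \cite[Lemma 3.15]{Ho00}, contrary to the hypothesis.

In every other case, some annulus has a core $c$ that misses $\gamma$. The layer between $S$ and $S'$ can be taken to be invariant in the transverse direction outside a neighborhood of $\gamma$. So the regluing along $c$ can be slid through this layer from $S$ to $S'$. The layer lies in the tight manifold $M$, so the dividing curves of $S'$ are essential. They miss $c$, and hence are parallel to it. Thus $N(S',-k)\cong N(S,-k)\cong M$, with $S'$ taken to a torus parallel to $S$. So $S'$ is good.

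Any isotopy from $T$ to a convex torus can be replaced by a sequence of bypass attachments and isotopies through convex tori \cite{Ho02}. Hence every convex torus isotopic to $T$ in $N$ is good. Every embedded disk misses some such torus, so $N$ has no overtwisted disk.
\end{proof}

\end{document}
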